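\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\orb}{\chi^{\mathrm{orb}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\title{Twisted point counts and the scarcity of Tate classes on moduli spaces of curves}
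\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in each genus $g\geq 3$, only finitely many irreducible symplectic local systems on the moduli space of curves have polynomial point count. We also show that the Tate part of the Hodge--Deligne polynomial of $\M_{g,n}$ is negligible compared with the Euler characteristic as $n$ grows.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $g\geq 2$, and let $\V$ be the local system on $\M_g$ whose fiber at a curve $C$ is $H^1(C)$. A partition $\lambda=(\lambda_1\geq\dots\geq\lambda_g\geq0)$ determines an irreducible symplectic local system $\V_\lambda\subset\V^{\otimes|\lambda|}$, of weight $|\lambda|$ and of some rank $d_\lambda$. Its \emph{twisted point count} is the following sum over isomorphism classes of smooth projective curves of genus $g$ over $\F_q$:
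\[
 N_{g,\lambda}(q):=\sum_{C/\F_q}\frac{\Tr(\mathrm{Frob}_q\mid \V_{\lambda,C})}{\#\Aut_{\F_q}(C)}.
\]
If $g=2$ and $|\lambda|$ is odd, the hyperelliptic involution forces this sum to vanish. \emph{Throughout, we take $|\lambda|$ even when $g=2$.}

\begin{thm}\label{thm:main}
For each $g\geq2$, the function $N_{g,\lambda}(q)$ is a polynomial in $q$ for only finitely many $\lambda$.
\end{thm}

\noindent The twisted counts are the irreducible constituents of the $S_n$-equivariant point counts of the spaces $\M_{g,n}$. Payne and Willwacher \cite{PW}, completing work with Canning and Larson \cite{CLPW}, showed that $\#\M_{g,n}(\F_q)$ is polynomial in positive genus exactly when $3g+2n\leq24$. Outside that range, their theorem says that \emph{some} $N_{g,\lambda}$ with $|\lambda|\leq n$ is not polynomial. A single partition could account for all such $n$. Theorem~\ref{thm:main} says that almost every partition does.

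In genus one, the corresponding statement follows from Eichler--Shimura theory. In genus two, the twisted counts are expressed by elliptic and Siegel modular forms \cite{FvdG,Petersen}. Automorphic methods also apply to moduli of abelian varieties \cite{CPT}. No such description of $\M_g$ is available for $g\geq3$, although many counts have been computed for small $g$ and $\lambda$; see \cite{BFG,BFP} and the survey \cite{Larson}.

\medskip

We prove nonpolynomiality without identifying any particular non-Tate motive. Instead, we show that non-Tate Frobenius eigenvalues are too numerous to cancel. For a prime $p$, let $m_\lambda(\alpha)$ be the alternating sum over $i$ of the multiplicities of $\alpha$ as an eigenvalue of $\mathrm{Frob}_p$ on $H^i_c(\M_{g,\overline\F_p},\V_\lambda)$.

\begin{thm}\label{thm:frobenius}
Fix $g\geq2$ and a prime $p$. If $g=4$ and $p\neq5$, consider only partitions with $|\lambda|$ even. There is a constant $c>0$ such that, for all but finitely many $\lambda$,
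\[
 \sum_{\alpha\notin p^{\Z}}|m_\lambda(\alpha)|\geq c\,d_\lambda .
\]
\end{thm}

For most $\lambda$, Hodge theory gives more. Given a graded mixed Hodge structure, write $h^{a,b}$ for the sum over all degrees of its Hodge numbers of type $(a,b)$, and $e^{a,b}$ for their alternating sum. Tate classes contribute only to the types $(a,a)$. Set
\[
 H_\lambda:=H^*_c(\M_{g,\CC},\V_\lambda)
 \qquad\mbox{and}\qquad
 \delta(\lambda):=\min_{\varepsilon\in\{\pm1\}^g}|\varepsilon_1\lambda_1+\dots+\varepsilon_g\lambda_g| .
\]

\begin{thm}\label{thm:hodge}
For each $g\geq2$, there are constants $c,C>0$ such that, for all but finitely many $\lambda$,
\[
 c\,d_\lambda\leq\dim H_\lambda\leq C\,d_\lambda
 \qquad\mbox{and}\qquad
 \sum_a h^{a,a}(H_\lambda)\leq\frac{C\,d_\lambda}{\sqrt{1+\delta(\lambda)}} .
\]
\end{thm}

\noindent Thus the proportion of Tate classes tends to zero as $\lambda$ moves away from finitely many hyperplanes. Summing over $\lambda$ gives a quantitative form of nonpolynomiality for curves with many marked points. Let $\Cc_g^n$ be the $n$th fiber power of the universal curve over $\M_g$.

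\begin{thm}\label{thm:marked}
Fix $g\geq3$. As $n\to\infty$,
\[
 \frac{\sum_a|e^{a,a}(H_c^*(\M_{g,n}))|}{|\chi(\M_{g,n})|}=O\bigl((\log n)^{-1/4}\bigr)
 \qquad\mbox{and}\qquad
 \frac{\sum_a h^{a,a}(H_c^*(\Cc_g^n))}{\dim H^*_c(\Cc_g^n)}=O\bigl(n^{-1/4}\bigr).
\]
\end{thm}

The proofs have three parts. Section~\ref{sec:hodge} is geometric. Following the idea of the basic lemma of Beilinson and Nori \cite{Beilinson,Nori}, we cut a level cover of $\M_g$ into finitely many pairs whose cohomology lies in a single degree for every local system. On each pair, Riemann--Roch then computes the dimensions of the graded pieces of the Hodge filtration, with no cancellation between degrees. The Weyl character formula makes these dimensions piecewise polynomial. The breaks occur near the signed sums of the $\lambda_i$, which also govern the Hodge types on Siegel modular varieties \cite[Chapter~VI]{FC}.

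Section~\ref{sec:arithmetic} is arithmetic. As in the equidistribution theorems for Hecke eigenvalues \cite{Serre,CDF}, we divide the trace formula by $d_\lambda$ and pass to a limit. Only curves with scalar Frobenius survive, and there are none over fields of nonsquare order. If the counts were polynomial, this would force the limit of the normalized Euler characteristics to vanish. The Harer--Zagier formula rules that out, except for one numerical coincidence in genus four, which we treat using a maximal curve over $\F_{25}$. Section~\ref{sec:marked} is analytic. It deduces Theorem~\ref{thm:marked} by estimating the multiplicity of each $\V_\lambda$.

These results fall short of uniformity in the genus. We do not prove that only finitely many \emph{pairs} $(g,\lambda)$ have polynomial count, nor that Tate classes on $\M_g$ become negligible as $g\to\infty$. Also, the first estimate in Theorem~\ref{thm:marked} concerns the Hodge--Deligne polynomial, and does not bound the individual cohomology groups of $\M_{g,n}$.

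\section{Point counts, weights, and characters}\label{sec:prelim}

We use $\ell$-adic coefficients in characteristic $p\neq\ell$, and fix an embedding $\overline\Q_\ell\subset\CC$. Constants denoted by $c$ and $C$ may change from line to line, but never depend on $\lambda$ or $n$. We write $\lambda\to\infty$ to mean that $\lambda$ leaves every finite set.

The trace formula for stacks \cite{Behrend} gives
\begin{equation}\label{eq:trace}
 N_{g,\lambda}(p^r)=\sum_\alpha m_\lambda(\alpha)\,\alpha^r\qquad(r\geq1).
\end{equation}

\begin{proof}[\normalfont\bfseries Proof that Theorem~\ref{thm:main} follows from Theorem~\ref{thm:frobenius}]
The sequences $(\alpha^r)_{r\geq1}$, for distinct nonzero $\alpha$, are linearly independent. Hence, if $N_{g,\lambda}$ is a polynomial, \eqref{eq:trace} shows that $m_\lambda(\alpha)=0$ for all $\alpha\notin p^\Z$. Now apply Theorem~\ref{thm:frobenius} with $p=5$.
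\end{proof}

We recall the standard comparison of weights. Let $n=|\lambda|$. The space $\M^{rt}_{g,n}$ of curves with rational tails is the complement of a relative normal crossings divisor in $\overline\M_{g,n}$, which is smooth and proper over $\Z$. By the weight spectral sequence, smooth proper base change, and purity \cite{Deligne,vdBE}, its compactly supported cohomology has the same weight filtration over $\CC$ and over $\overline\F_p$. The cohomology of $\V_\lambda$ is cut out of it by a rational linear combination of relative correspondences defined over $\Z$; see \cite{PTY}. Therefore $H_c^*(\M_{g,\overline\F_p},\V_\lambda)$ has the same dimension as $H_\lambda$, every eigenvalue has absolute value $p^{w/2}$ for an integer $w\leq|\lambda|+6g-6$, and
\begin{equation}\label{eq:weights}
 e_w(\lambda):=\sum_{a+b=w}e^{a,b}(H_\lambda)=\sum_{|\alpha|=p^{w/2}}m_\lambda(\alpha).
\end{equation}

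Let $\spc_\lambda$ be the irreducible character of $\mathrm{Sp}_{2g}$ with highest weight $\lambda$, and put $\rho=(g,\dots,1)$. On an element with eigenvalues $z_1^{\pm1},\dots,z_g^{\pm1}$, Weyl's formula reads
\begin{equation}\label{eq:weyl}
 \Delta(z)\,\spc_\lambda(z)=\det\bigl(z_j^{\lambda_i+\rho_i}-z_j^{-\lambda_i-\rho_i}\bigr),
\end{equation}
where
\begin{equation}\label{eq:denominator}
 \Delta(z)=\det\bigl(z_j^{\rho_i}-z_j^{-\rho_i}\bigr)
 =\pm(z_1\cdots z_g)^{-g}\prod_{i<j}(z_i-z_j)\prod_{i\leq j}(1-z_iz_j).
\end{equation}
There are $g^2$ positive roots. Thus $\Delta$ vanishes to order $g^2$ at $(1,\dots,1)$, and $d_\lambda\leq C(1+\lambda_1)^{g^2}$.

\begin{lem}\label{lem:ratio}
If $h\in\mathrm{USp}(2g)$ and $h\neq\pm1$, then $\spc_\lambda(h)/d_\lambda\to0$ as $\lambda\to\infty$.
\end{lem}
\begin{proof}
The invariant probability measure on the conjugacy class of $h$ acts on the representation with highest weight $\lambda$ by the scalar $\spc_\lambda(h)/d_\lambda$. Ragozin \cite{Ragozin} proved that, for a noncentral conjugacy class in a compact connected simple Lie group, some convolution power of this measure is absolutely continuous. Apply the Riemann--Lebesgue lemma to that power.
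\end{proof}

\section{A generating function for the Hodge filtration}\label{sec:hodge}

In this section we work over $\CC$ and prove the following bounds.

\begin{prop}\label{prop:bounds}
There is a constant $C$ such that, for every $\lambda$, the Hodge numbers of $H_\lambda$ satisfy
\begin{align}
 \sum_{a,b}\bigl(1+\bigl|a+b-|\lambda|\bigr|\bigr)h^{a,b}&\leq C\,d_\lambda,\label{eq:tight}\\
 \sum_a h^{a,a}&\leq C\,d_\lambda\,(1+\delta(\lambda))^{-1/2}.\label{eq:diagonal}
\end{align}
\end{prop}

Let $M$ be the moduli space of curves of genus $g$ with symplectic level-three structure. It is a smooth quasi-projective variety, and $\M_g=[M/G]$ with $G=\mathrm{Sp}_{2g}(\F_3)$. In particular, $H_\lambda=H_c^*(M,\V_\lambda)^G$. We use Saito's theory \cite{Saito} for mixed Hodge structures on cohomology with coefficients, and for their compatibility with long exact sequences and duality.

\subsection{The Riemann--Roch formula}
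Let $X\subset M$ be a smooth locally closed subvariety of pure dimension $k$. Define
\[
 \Gamma_X(t):=\sum_{i,a}(-1)^i\dim\gr_F^aH^i(X,\V_\lambda)\;t^{2a-|\lambda|}.
\]
Choose a smooth projective compactification $\overline X$ with simple normal crossings boundary $\partial$. The local monodromies of $\V$ are quasi-unipotent and trivial modulo $3$, and hence unipotent. Let $\mathcal V$ and $\mathcal V_\lambda$ be Deligne's canonical extensions of $\V$ and $\V_\lambda$. Write $x_1,\dots,x_g$ for the Chern roots of $E=F^1\mathcal V$, and $y_1,\dots,y_k$ for those of $\Omega^1_{\overline X}(\log\partial)$.

\begin{lem}\label{lem:RR}
We have
\begin{equation}\label{eq:RR}
 \Gamma_X(t)=\int_{\overline X}\td(\overline X)\,\prod_{j=1}^k(1-t^2e^{y_j})\;\spc_\lambda(te^{x_1},\dots,te^{x_g}).
\end{equation}
\end{lem}
\begin{proof}
This is a case of the Atiyah--Meyer formula for variations of Hodge structure; compare \cite{MS}. The filtered complex $\Omega^\bullet_{\overline X}(\log\partial)\otimes\mathcal V_\lambda$ computes $H^*(X,\V_\lambda)$ with its Hodge filtration, and its spectral sequence degenerates at $E_1$ \cite{Saito}. Hence
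\[
 \Gamma_X(t)=\sum_{r,s}(-t^2)^r\,t^{2s-|\lambda|}\,\chi\bigl(\overline X,\Omega^r_{\overline X}(\log\partial)\otimes\gr_F^s\mathcal V_\lambda\bigr).
\]
For unipotent monodromy, the canonical extension and its Hodge filtration commute with tensor products and direct summands. Since $\gr_F^1\mathcal V=E$ and $\gr_F^0\mathcal V=E^\vee$, it follows that
\[
 \sum_s t^{2s-|\lambda|}\ch(\gr_F^s\mathcal V_\lambda)=\spc_\lambda(te^{x_1},\dots,te^{x_g}).
\]
The lemma now follows from Hirzebruch--Riemann--Roch.
\end{proof}

\begin{lem}\label{lem:structure}
There are positive constants $B,C,D$, depending on $X$ but not on $\lambda$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $|\Gamma_X(1)|+|\Gamma_X'(1)|\leq C\,d_\lambda$.
\item On the integers $m\equiv|\lambda|\pmod2$ with $|m|\leq\delta(\lambda)-B$, the coefficient $[t^m]\Gamma_X$ agrees with a polynomial in $m$ of degree less than $D$.
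\end{enumerate}
\end{lem}
\begin{proof}
We grade cohomology classes by complex codimension. Put $Y(t)=\prod_j(1-t^2e^{y_j})$ and $S(t)=\spc_\lambda(te^{x_1},\dots,te^{x_g})$. The class $Y(1)$ has degree $k$, and $Y'(1)$ has components only in degrees at least $k-1$. Because $\spc_\lambda(z)=\spc_\lambda(z^{-1})$, the class $S(1)$ equals $d_\lambda$ plus terms of degree at least two, and $S'(1)$ has no term of degree zero. Therefore
\[
 \Gamma_X(1)=d_\lambda\int_{\overline X}Y(1)
 \qquad\mbox{and}\qquad
 \Gamma_X'(1)=d_\lambda\int_{\overline X}\td(\overline X)\,Y'(1).
\]
This proves (i).

For (ii), put $R=g(g+1)/2$. Each homogeneous component of the determinant in \eqref{eq:weyl} is alternating in $z_1,\dots,z_g$ and has degree $\sum\varepsilon_i(\lambda_i+\rho_i)$ for some $\varepsilon\in\{\pm1\}^g$. By \eqref{eq:denominator}, every monomial of the symmetric Laurent polynomial
\[
 \spc_\lambda(z)\prod_{i\leq j}(1-z_iz_j)
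\]
therefore has total degree in one of the intervals $\sum\varepsilon_i\lambda_i+[0,2R]$. Let $\Pi(t)=\prod_{i\leq j}(1-t^2e^{x_i+x_j})$. The exponents of $t$ in $\Pi(t)S(t)$ lie in the same intervals.

In $H^*(\overline X)[t]$ we have $\Pi=(1-t^2)^R-\nu$, where $\nu^{k+1}=0$. So $\Pi$ divides $(1-t^2)^D$ for $D=R(k+1)$, with a quotient of degree at most $2Rk$ in $t$. By \eqref{eq:RR}, the exponents of $(1-t^2)^D\Gamma_X(t)$ lie in the intervals
\[
 \sum\varepsilon_i\lambda_i+[0,2D+2k].
\]
None of these meets the range $|m|<\delta(\lambda)-2D-2k$. In that range, the $D$th finite difference, with step two, of the coefficients of $\Gamma_X$ vanishes. This gives (ii) with $B=2D+2k+1$.
\end{proof}

\subsection{Pairs with cohomology in one degree}
We will use the following elementary inequality, proved in Section~\ref{sec:auxiliary}.

\begin{lem}\label{lem:polynomial}
For each $D\geq1$ there is a constant $C_D$ such that every polynomial $P$ of degree less than $D$ and every integer $L\geq1$ satisfy
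\[
 \max_{1\leq i\leq L}|P(i)|\leq\frac{C_D}{L}\sum_{i=1}^L|P(i)|.
\]
\end{lem}

Now suppose that $X$ is affine. Embed it as a closed subvariety of an affine space, and let $X'$ be a general hyperplane section. Then $X'$ is smooth and affine of dimension $k-1$, and is empty if $k=0$. The Lefschetz theorem for smooth quasi-projective varieties says that $(X,X')$ is $(k-1)$-connected \cite[Part~II, \S1.2]{GM}. Together with Artin vanishing on $X$ and $X'$, this gives
\[
 H^i(X,X';\V_\lambda)=0\qquad(i\neq k)
\]
for all $\lambda$ simultaneously. Put $A_\lambda=H^k(X,X';\V_\lambda)$.

\begin{lem}\label{lem:cell}
The Hodge numbers of $A_\lambda$ satisfy \eqref{eq:tight} and \eqref{eq:diagonal}, with a constant depending only on $(X,X')$.
\end{lem}
\begin{proof}
The long exact sequence of the pair gives
\begin{equation}\label{eq:cell}
 \sum_{a,b}h^{a,b}\,t^{2a-|\lambda|}=(-1)^k\bigl(\Gamma_X(t)-\Gamma_{X'}(t)\bigr).
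\end{equation}
It also shows that all weights of $A_\lambda$ are at least $|\lambda|$, since $X$ and $X'$ are smooth. Hodge symmetry then gives
\[
 \sum_{a,b}\bigl|a+b-|\lambda|\bigr|\,h^{a,b}
 =\sum_{a,b}(a+b-|\lambda|)\,h^{a,b}
 =\sum_{a,b}(2a-|\lambda|)\,h^{a,b}.
\]
The last sum is the derivative of \eqref{eq:cell} at $t=1$. Thus \eqref{eq:tight} follows from Lemma~\ref{lem:structure}(i).

Choose $B$ and $D$ as in Lemma~\ref{lem:structure}, valid for both $X$ and $X'$, and write $\delta=\delta(\lambda)$. For bounded $\delta$, the estimate \eqref{eq:diagonal} follows from \eqref{eq:tight}, so assume $\delta\geq\max\{4,2B\}$. The coefficients of \eqref{eq:cell} are nonnegative, and their sum is at most $Cd_\lambda$. Those with $|2a-|\lambda||\leq\delta-B$ are consecutive values of a polynomial of degree less than $D$, and there are at least $\delta/2$ of them. By Lemma~\ref{lem:polynomial}, each is at most $Cd_\lambda/\delta$. Since $\sqrt\delta\leq\delta-B$, we obtain
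\[
 \sum_{|2a-|\lambda||\leq\sqrt\delta}h^{a,a}\leq(\sqrt\delta+1)\frac{Cd_\lambda}{\delta}.
\]
By \eqref{eq:tight}, the remaining $h^{a,a}$ have sum at most $Cd_\lambda/\sqrt\delta$. This proves \eqref{eq:diagonal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounds}]
For $X$ smooth and affine, we have
\[
 h^{a,b}(H^*(X,\V_\lambda))\leq h^{a,b}(A_\lambda)+h^{a,b}(H^*(X',\V_\lambda)).
\]
By Lemma~\ref{lem:cell} and induction on $k$, both bounds hold for $H^*(X,\V_\lambda)$. Poincar\'e duality replaces $(a,b)$ by $(k+|\lambda|-a,\,k+|\lambda|-b)$. This preserves the diagonal and changes $|a+b-|\lambda||$ by at most $2k$, so both bounds also hold for $H_c^*(X,\V_\lambda)$.

Finally, stratify $M$ by finitely many smooth affine varieties. Hodge numbers with compact support are subadditive over the strata, and $H_\lambda$ is a summand of $H_c^*(M,\V_\lambda)$.
\end{proof}

\begin{rem}
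The proof applies to any complex variety carrying a family of principally polarized abelian varieties with level-three structure. Proposition~\ref{prop:bounds} therefore also holds for symplectic local systems on $\mathcal A_g$, on Hurwitz spaces, and on strata of differentials.
\end{rem}

\section{Arithmetic proof of nonpolynomiality}\label{sec:arithmetic}

\subsection{Two limits}
Let $\Hyp_g\subset\M_g$ be the hyperelliptic locus, and let $\orb$ denote the orbifold Euler characteristic. The following limit is the leading term of the usual fixed point formula; see \cite{HZ,Gorsky} for exact formulas of this kind.

\begin{lem}\label{lem:euler}
Let $\lambda\to\infty$ with $\epsilon=(-1)^{|\lambda|}$ fixed. Then
\[
 \frac1{d_\lambda}\sum_we_w(\lambda)\longrightarrow\orb(\M_g)+\epsilon\,\orb(\Hyp_g).
\]
The limit vanishes only for $(g,\epsilon)=(4,-1)$ and the excluded case $(2,-1)$.
\end{lem}
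\begin{proof}
The Euler characteristic of $H_c^*(M,\V_\lambda)^G$ is the average of the Lefschetz numbers of the elements of $G$. Thus
\[
 \sum_we_w(\lambda)=\frac1{|G|}\sum_{\gamma\in G}\ \sum_{Z\subset M^\gamma}\chi_c(Z)\,\spc_\lambda(h_Z).
\]
Here $Z$ runs over the components of the fixed locus, and $h_Z$ is the action on $H^1$ of the corresponding automorphism of a curve in $Z$. Each $h_Z$ has finite order, so it is conjugate into $\mathrm{USp}(2g)$. The identity is the only automorphism of a curve acting by $1$, and a hyperelliptic involution is the only one acting by $-1$. By Lemma~\ref{lem:ratio}, the other terms are $o(d_\lambda)$. This gives the limit.

The Harer--Zagier formula \cite{HZ} and the description of hyperelliptic curves by their branch points give
\[
 \orb(\M_g)=\frac{B_{2g}}{4g(g-1)}
 \qquad\mbox{and}\qquad
 \orb(\Hyp_g)=\frac{\chi(\M_{0,2g+2})}{2\,(2g+2)!}=-\frac1{8g(g+1)(2g+1)},
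\]
where $B_{2g}$ is a Bernoulli number. For $g\geq5$ we have $|B_{2g}|\geq5/66>1/(4g)$, so the first number is larger in absolute value. The remaining values are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
 g&2&3&4\\ \hline
 \orb(\M_g)&-\frac1{240}&\frac1{1008}&-\frac1{1440}\\
 \orb(\Hyp_g)&-\frac1{240}&-\frac1{672}&-\frac1{1440}
\end{array}
\]
This proves the last assertion.
\end{proof}

For a curve $C$ over $\F_q$, the eigenvalues of $q^{-1/2}\mathrm{Frob}_q$ on $H^1$ determine a conjugacy class $h_C$ in $\mathrm{USp}(2g)$. Let $W_\pm(q)$ be the sum of $1/\#\Aut_{\F_q}(C)$ over the curves of genus $g$ with $h_C=\pm1$.

\begin{lem}\label{lem:tracelimit}
Fix $q$, and let $\lambda\to\infty$ with $\epsilon=(-1)^{|\lambda|}$ fixed. Then
\[
 \frac{N_{g,\lambda}(q)}{d_\lambda\,q^{|\lambda|/2}}\longrightarrow W_+(q)+\epsilon\,W_-(q).
\]
The limit is zero if $q$ is not a square. It is nonzero if $g=4$ and $q=25$.
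\end{lem}
\begin{proof}
The trace of Frobenius on $\V_{\lambda,C}$ is $q^{|\lambda|/2}\spc_\lambda(h_C)$, and there are finitely many curves of genus $g$ over $\F_q$. The limit therefore follows from Lemma~\ref{lem:ratio}. If $h_C=\pm1$, then
\[
 \#C(\F_q)=q+1\mp2g\sqrt q,
\]
so $q$ is a square.

Let $g=4$ and $q=25$. Since $26-40<0$, we have $W_+(25)=0$. On the other hand, the smooth projective model of $y^5+y=x^3$ has genus four and one point at infinity. There are $13$ elements $x\in\F_{25}$ with $x^3\in\F_5$, and each gives $5$ values of $y$. This curve thus has $66=26+40$ points, which forces $h_C=-1$. Hence $W_-(25)>0$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:frobenius}]
Put $\tau_\lambda=d_\lambda^{-1}\sum_{\alpha\notin p^\Z}|m_\lambda(\alpha)|$. If the theorem fails, there is a sequence $\lambda\to\infty$ of partitions allowed in its statement, with $\epsilon=(-1)^{|\lambda|}$ fixed, along which $\tau_\lambda\to0$.

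For $k\in\Z$, define
\[
 \mu_\lambda(k):=e_{|\lambda|+k}(\lambda)/d_\lambda .
\]
This vanishes for $k>6g-6$, and \eqref{eq:tight} gives $\sum_k(1+|k|)\,|\mu_\lambda(k)|\leq C$. After passing to a subsequence, we may therefore assume that $\mu_\lambda$ converges to some $\mu$ in $\ell^1(\Z)$. Set
\[
 \Phi(t):=\sum_{k\leq6g-6}\mu(k)\,t^k\qquad(t\geq1).
\]
Lemma~\ref{lem:euler} and convergence in $\ell^1(\Z)$ give
\begin{equation}\label{eq:Phi1}
 \Phi(1)=\orb(\M_g)+\epsilon\,\orb(\Hyp_g).
\end{equation}

Now fix $q=p^r$. Replacing $\alpha$ by $|\alpha|$ in \eqref{eq:trace} affects only terms with $\alpha\notin p^\Z$. By \eqref{eq:weights} and the upper bound on the weights,
\[
 \left|\frac{N_{g,\lambda}(q)}{d_\lambda\,q^{|\lambda|/2}}-\sum_k\mu_\lambda(k)\,q^{k/2}\right|\leq2q^{3g-3}\tau_\lambda .
\]
Hence Lemma~\ref{lem:tracelimit} gives
\begin{equation}\label{eq:Phiq}
 \Phi(p^{r/2})=W_+(p^r)+\epsilon\,W_-(p^r)\qquad(r\geq1).
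\end{equation}
In particular, $\Phi(p^{r/2})=0$ for every odd $r$. If $\mu$ were nonzero, and $k_0$ were the largest integer in its support, then $t^{-k_0}\Phi(t)$ would tend to $\mu(k_0)\neq0$ as $t\to\infty$. We conclude that $\mu=0$.

By \eqref{eq:Phi1} and Lemma~\ref{lem:euler}, this forces $g=4$ and $\epsilon=-1$. Our hypotheses then give $p=5$. But \eqref{eq:Phiq} with $r=2$ and Lemma~\ref{lem:tracelimit} show that $\Phi(5)\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
The upper bounds are contained in Proposition~\ref{prop:bounds}. By the comparison in Section~\ref{sec:prelim}, we have $\dim H_\lambda\geq\sum_\alpha|m_\lambda(\alpha)|$. The lower bound thus follows from Theorem~\ref{thm:frobenius} with $p=5$.
\end{proof}

\section{Analytic estimates for marked points}\label{sec:marked}

Assume $g\geq3$ and $n\geq3$, and write $\LL=\Q(-1)$. Define integers $b_{\lambda,j}$ and $c_{\lambda,j}$, depending on $n$, by the following identities in the representation ring of $\mathrm{GSp}_{2g}$:
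\begin{equation}\label{eq:multiplicities}
 (1+\V+\LL)^n=\sum_{\lambda,j}b_{\lambda,j}\V_\lambda\LL^j,
 \qquad
 \prod_{i=0}^{n-1}(1-\V+\LL-i)=\sum_{\lambda,j}c_{\lambda,j}\V_\lambda\LL^j.
\end{equation}
Put $b_\lambda=\sum_jb_{\lambda,j}$ and $c_\lambda=\sum_j|c_{\lambda,j}|$.

The Leray spectral sequence of the smooth projective map $\Cc_g^n\to\M_g$ degenerates, and Tate twists preserve the diagonal Hodge types. Hence
\begin{equation}\label{eq:power}
 \dim H_c^*(\Cc_g^n)=\sum_\lambda b_\lambda\dim H_\lambda,
 \qquad
 \sum_ah^{a,a}(H_c^*(\Cc_g^n))=\sum_\lambda b_\lambda\sum_ah^{a,a}(H_\lambda).
\end{equation}
The space $\M_{g,n}$ is the complement of the diagonals in $\Cc_g^n$. Inclusion--exclusion expresses its Hodge--Deligne polynomial through those of the $\Cc_g^k$, with the coefficients of the falling factorial. This gives $e^{a,b}(H_c^*(\M_{g,n}))=\sum_{\lambda,j}c_{\lambda,j}\,e^{a-j,b-j}(H_\lambda)$, and so
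\begin{equation}\label{eq:open}
 \sum_a|e^{a,a}(H_c^*(\M_{g,n}))|\leq\sum_\lambda c_\lambda\sum_ah^{a,a}(H_\lambda).
\end{equation}
Finally, let $P_n=\prod_{i=0}^{n-1}(2g-2+i)$. For $n>2g+2$, the marked curves have no automorphisms, and therefore
\begin{equation}\label{eq:chi}
 |\chi(\M_{g,n})|=|\orb(\M_g)|\,P_n\neq0.
\end{equation}

The next two estimates are proved in Section~\ref{sec:auxiliary}.

\begin{lem}\label{lem:multiplicity}
There is a constant $C$ such that, for all $\lambda$ and all $n\geq3$,
\begin{align*}
 c_\lambda&\leq C\,P_n\,s^{g^2+g}e^{-s\lambda_1},&&\mbox{where }s=(\log n)^{-1/2},\\
 b_\lambda&\leq C\,(2g+2)^n\,s^{g^2+g}e^{-s\lambda_1},&&\mbox{where }s=n^{-1/2}.
\end{align*}
\end{lem}

\begin{lem}\label{lem:sum}
For $0<s\leq1$,
\[
 s^{g^2+g}\sum_\lambda\frac{d_\lambda\,e^{-s\lambda_1}}{\sqrt{1+\delta(\lambda)}}\leq C\,s^{1/2}.
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:marked}]
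By \eqref{eq:diagonal} and Lemmas~\ref{lem:multiplicity} and~\ref{lem:sum}, the right-hand side of \eqref{eq:open} is at most $CP_n(\log n)^{-1/4}$. With \eqref{eq:chi}, this proves the first assertion.

In the same way, the second sum in \eqref{eq:power} is at most $C(2g+2)^nn^{-1/4}$. We have $\sum_\lambda b_\lambda d_\lambda=(2g+2)^n$. By Lemma~\ref{lem:multiplicity}, the finitely many exceptional partitions in Theorem~\ref{thm:hodge} contribute $o((2g+2)^n)$ to this sum. Thus $\dim H_c^*(\Cc_g^n)\geq c\,(2g+2)^n$ for large $n$, and the second assertion follows.
\end{proof}

\section{Proofs of the auxiliary estimates}\label{sec:auxiliary}

\subsection{Proof of Lemma~\ref{lem:polynomial}}
If $L<D$, any constant $C_D\geq D$ works. Otherwise put $r=\lfloor L/D\rfloor\geq L/(2D)$. For $1\leq i\leq r$, interpolate $P$ at the nodes $i,i+r,\dots,i+(D-1)r$. The Lagrange basis polynomials are bounded on $[1,L]$ by $(L/r)^{D-1}$, so
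\[
 \max_{[1,L]}|P|\leq(2D)^{D-1}\sum_{j=0}^{D-1}|P(i+jr)|.
\]
The $r$ sets of nodes are disjoint. Averaging over $i$ proves the lemma with $C_D=(2D)^D$.\hfill\qed

\subsection{Proof of Lemma~\ref{lem:multiplicity}}
Evaluate the second identity in \eqref{eq:multiplicities} on the element of $\mathrm{GSp}_{2g}$ with eigenvalues $vz_i^{\pm1}$ and multiplier $v^2$. With
\[
 \xi:=v\sum_{i=1}^g(z_i+z_i^{-1})-v^2-1,
 \qquad\xi_0:=2g-2,
 \qquad\mbox{and}\qquad f:=\prod_{i=0}^{n-1}(\xi+i),
\]
formula \eqref{eq:weyl} gives
\begin{equation}\label{eq:coefficient}
 c_{\lambda,j}=(-1)^n\,[z^{\lambda+\rho}v^w]\,\Delta(z)f,\qquad w=|\lambda|+2j.
\end{equation}
Let $u=\log n=s^{-2}$. The inequality $|1+\eta|\leq\exp(\re\eta+|\eta|^2/2)$ shows that, for $\xi$ in a fixed bounded set,
\begin{equation}\label{eq:product}
 \frac{|f|}{P_n}=\prod_{i=0}^{n-1}\left|1+\frac{\xi-\xi_0}{\xi_0+i}\right|\leq Ce^{u(\re\xi-\xi_0)}.
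\end{equation}

We apply Cauchy's formula to \eqref{eq:coefficient} on the torus
\[
 v=e^{\sigma s+\sqrt{-1}\,\theta_0},\qquad z_1=e^{s+\sqrt{-1}\,\theta_1},\qquad z_i=e^{\sqrt{-1}\,\theta_i}\quad(2\leq i\leq g),
\]
with a sign $\sigma=\pm1$ to be chosen. The function $|\Delta f|$ is invariant under $(z,v)\mapsto(-z,-v)$. It therefore suffices to estimate it for $|\theta_0|\leq\pi/2$ and $|\theta_i|\leq\pi$.

First consider the unshifted torus, where $s$ is replaced by $0$. Writing $y=\cos\theta_0\in[0,1]$, we have
\[
 \xi_0-\re\xi=2y\sum_{i=1}^g(1-\cos\theta_i)+2(1-y)(g-1-y)\geq\kappa|\theta|^2
\]
for some $\kappa>0$. The inequality uses $g-1-y\geq1$, which holds because $g\geq3$. At the identity, the derivatives of $\xi$ with respect to $\log z_1$ and $\log v$ are $0$ and $\xi_0$, respectively. The shift therefore changes $\xi$ by $\sigma s\xi_0+O(s|\theta|+s^2)$. Since $us^2=1$, estimate \eqref{eq:product} gives, on the shifted torus,
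\[
 |f|\leq CP_n\exp\bigl(\sigma su\xi_0-\kappa u|\theta|^2/2\bigr).
\]
We also have $|\Delta|\leq C(s+|\theta|)^{g^2}$. Integrating over the $g+1$ angles yields
\[
 |c_{\lambda,j}|\leq CP_n\,s^{g^2+g+1}\exp\bigl(-s\lambda_1-\sigma s(w-u\xi_0)\bigr).
\]
Choose $\sigma$ so that $\sigma(w-u\xi_0)\geq0$. Since $\sum_{w\in\Z}e^{-s|w-u\xi_0|}\leq C/s$, summing over $j$ proves the bound for $c_\lambda$.

For the second bound, we have $b_\lambda=[z^{\lambda+\rho}]\,\Delta(z)\,\beta(z)^n$, where $\beta(z)=2+\sum_i(z_i+z_i^{-1})$. On the unit torus, $\beta$ is real and at least $2-2g$, and its unique maximum $2g+2$ is nondegenerate. Hence $|\beta|\leq(2g+2)e^{-\kappa|\theta|^2}$ there, for some $\kappa>0$. Shifting $z_1$ as above, now with $s=n^{-1/2}$, changes $\beta$ by $O(s|\theta|+s^2)$. So $|\beta|^n\leq C(2g+2)^ne^{-\kappa n|\theta|^2/2}$ on the shifted torus. Integrating over the $g$ angles gives the bound for $b_\lambda$.\hfill\qed

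\subsection{Proof of Lemma~\ref{lem:sum}}
Fix $\lambda_1=k$. There are at most $(k+1)^{g-2}$ choices of $\lambda_2,\dots,\lambda_{g-1}$. For each such choice and each sign vector $\varepsilon$, the sum $\sum\varepsilon_i\lambda_i$ takes distinct integer values as $\lambda_g$ runs through at most $k+1$ possibilities. Therefore
\[
 \sum_{\lambda_g}(1+\delta(\lambda))^{-1/2}
 \leq\sum_\varepsilon\sum_{\lambda_g}\Bigl(1+\Bigl|\sum_i\varepsilon_i\lambda_i\Bigr|\Bigr)^{-1/2}
 \leq C(k+1)^{1/2}.
\]
Using $d_\lambda\leq C(k+1)^{g^2}$, we obtain
\[
 \sum_\lambda\frac{d_\lambda\,e^{-s\lambda_1}}{\sqrt{1+\delta(\lambda)}}
 \leq C\sum_{k\geq0}(k+1)^{g^2+g-3/2}e^{-sk}\leq C\,s^{-g^2-g+1/2},
\]
as required.\hfill\qed

\end{document}
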